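\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{remark}[subsection]{Remark}

\def\fgl{\mathfrak{gl}}
\def\Z{\mathbb{Z}} \def\N{\mathbb{N}} \def\Q{\mathbb{Q}} \def\K{\mathbb{K}}
\def\BH{\mathbb{H}} \def\BD{\mathbb{D}} \def\BF{\mathbb{F}}
\def\R{\mathbf{R}} \def\bU{\mathbf{U}} \def\bA{\mathbf{A}}
\def\CU{\mathcal{U}} \def\CS{\mathcal{S}} \def\CK{\mathcal{K}} \def\fC{\mathfrak{C}}
\def\p{\mathbf{p}} \def\q{\mathbf{q}} \def\br{\mathbf{r}} \def\bi{\mathbf{i}}
\def\val{\operatorname{val}} \def\Sym{\operatorname{Sym}} \def\Res{\operatorname{Res}}

\begin{document}

\title{A canonical basis of quantum toroidal $\fgl_1$}
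\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the integral shuffle algebra (the $K$-theory of the semi-nilpotent commuting stacks) to an integral form of the whole of quantum toroidal $\fgl_1$, with trivial central charge. We prove that this form has a canonical basis which is permuted by $SL_2(\Z)$ and has positive structure constants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Quantum toroidal $\fgl_1$ is studied both for its geometry and for its symmetry. These two features live on different algebras: moduli stacks produce one half of it, while the symmetry only exists on the whole. To fix notation, let
$$
\R=\Z[v^{\pm1},m^{\pm1}],\qquad \K=\Q(v,m),\qquad (q_1,q_2,q_3)=(-vm,\ v^{-2},\ -v/m).
$$
Let $\CU$ be the elliptic Hall algebra of \cite{BS} over $\K$, that is, quantum toroidal $\fgl_1$ with trivial central charge. It has generators $P_p$ for $p\in\Z^2\setminus0$, and $SL_2(\Z)$ acts on it by $g(P_p)=P_{gp}$. Its \textbf{bar involution} is the anti-automorphism which inverts $v$ and fixes $m$ and all the $P_p$.

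\subsection{} The half $\CU^>$, generated by the $P_{(r,d)}$ with $r>0$, is well understood. It comes from the localized $K$-theory of commuting stacks \cite{SV2}, and it is a shuffle algebra \cite{N1}. Negu\c{t} \cite{N2} described the non-localized $K$-theory of the semi-nilpotent commuting stacks and gave a PBW basis for it. After extending scalars to $\R$, this is an integral form
$$
\CS\subset\CU^>.
$$
In another direction, Schiffmann \cite{S} built a canonical basis of a completed half, out of perverse sheaves on the stack of coherent sheaves on an elliptic curve. Neither construction is stable under $SL_2(\Z)$. The recent categorical work \cite{BeLM} also treats a half, and expresses the hope that the whole can be recovered from it. At the level of algebras, the question is the following.

\begin{problem}\label{prob}
Extend $\CS$ to an integral form of $\CU$, and find a basis of this form which is positive and $SL_2(\Z)$-invariant.
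\end{problem}

A \textbf{configuration} $\p$ is a finite multiset of nonzero vectors in $\Z^2$. We write $\ell(\p)$ for the number of its elements and $|\p|$ for their sum. For $n\ge\ell(\p)$, let $\p^n$ be obtained by adding $n-\ell(\p)$ zero vectors, and let $\p^n+w$ be its translate by $w\in\Z^2$. The \textbf{right half-plane} is the set of $(r,d)$ with $r>0$. Our main result solves Problem \ref{prob}.

\begin{theorem}\label{thm:main}
Let $\bU\subset\CU$ be the $\R$-subalgebra generated by the $SL_2(\Z)$-translates of $\CS$. It has an $\R$-basis $\{c_\p\}$, indexed by all configurations, which is also a $\K$-basis of $\CU$. Writing $c_\p c_\q=\sum_\br N_{\p,\q}^\br\,c_\br$, the following hold.
\begin{enumerate}
\item[(a)] We have $\overline{c_\p}=c_\p$ and $g(c_\p)=c_{g\p}$ for all $g\in SL_2(\Z)$.
\item[(b)] Every $N_{\p,\q}^\br$ lies in $\N[v^{\pm1},m^{\pm1}]$.
\item[(c)] The $c_\p$ with $\p$ in the right half-plane form a basis of $\CS$. They are dual to Schiffmann's simple perverse sheaves.
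\item[(d)] The half determines the whole: given $\p,\q,\br$, for all large $n$ and all $w$ with large first coordinate,
$$
N_{\p,\q}^\br=v^{\det(w,\,|\p|-|\q|)}\,N_{\p^n+w,\ \q^n+w}^{\br^n+2w}.
$$
\end{enumerate}
\end{theorem}

The basis is characterized in Proposition \ref{prop:limit}. For example, if $a$ is primitive, then $c_{\{a\}}=P_a$ and $P_aP_{-a}=c_{\{a,-a\}}+1$. If $a+a'+a''=0$ and $\det(a,a')=1$, then
$$
P_aP_{a'}P_{a''}=c_{\{a,a',a''\}}+v\,c_{\{a,-a\}}+v^{-1}c_{\{a',-a'\}}+v\,c_{\{a'',-a''\}}+v+m+m^{-1}.
$$

Theorem \ref{thm:main} does not cover nontrivial central charges, and there is an obstruction to extending it as stated. With a central charge $C$, the commutator $[P_a,P_{-a}]$ equals
$$
\pm\frac{(v-v^{-1})(C-C^{-1})}{v+v^{-1}+m+m^{-1}},
$$
which is not a Laurent polynomial. So no $\R[C^{\pm1}]$-subalgebra containing $P_a$ and $P_{-a}$ can have a basis containing $1$.

\subsection{} Our proof compares two kinds of leading terms. On one side, $\CS$ has a PBW basis $\{E_\p\}$, from which the Kazhdan--Lusztig algorithm produces a basis $\{b_\p\}$. On the other, there are homomorphisms $\pi_n$ from $\CU^>$ to algebras of difference operators in $n$ variables. These contain explicit operators $\chi_\p$ whose coefficients are products of Schur polynomials, with $\chi_\p=0$ if $\ell(\p)>n$. The main step is the following congruence.

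\begin{lemma}\label{lem:main}
For every configuration $\p$ in the right half-plane, $\pi_n(E_\p)\equiv\chi_\p$ modulo $v$.
\end{lemma}

The left side is compatible with linear maps of $\Z^2$, and the right side with translations. Any $n$ vectors can be translated into a narrow cone, so the two compatibilities together produce an invariant basis for each $n$ (Section \ref{sec:daha}). In Section \ref{sec:limit} we show that these bases come from a single basis of $\CU$ when $n$ is large. Positivity then reduces to the half, where it follows from purity (Section \ref{sec:curve}).

\subsection{} The images of the $\pi_n$ lie in spherical double affine Hecke algebras \cite{SV1}. These are also $K$-theoretic Coulomb branches, whose relation to integral shuffle algebras is studied in \cite{JN}. For each fixed $n$, Cautis and Williams \cite{CW} constructed a positive basis from coherent sheaves and conjectured that it is compatible with $S$-duality, as predicted in \cite{KS}. Gaiotto \cite{G} proposed describing canonical bases of Coulomb branches through their coefficients as difference operators, and Proposition \ref{prop:finite} is in that spirit. We do not use the basis of \cite{CW}, and we do not compare it with ours.

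Dual canonical bases were matched with bases of other Coulomb branches in \cite{FF,CV}. Localizing a dual canonical basis is an idea from the theory of quantum unipotent cells \cite{KO}, and building a whole quantum group by stabilization goes back to \cite{BLM}. For whole quantum groups of finite type, a positive basis is given in \cite{Q}. Theorem \ref{thm:main} may also be viewed as an infinite rank analogue of positivity for the skein algebra of the punctured torus \cite{T,Bo}.

\section{The shuffle algebra}

\subsection{}\label{sub:alg} Let $\kappa_k=v^k+v^{-k}-(-m)^k-(-m)^{-k}$. The relations of $\CU$ say that $P_p$ and $P_{p'}$ commute if $p,p'$ are collinear, and that
\begin{equation}\label{eq:rel}
[P_p,P_{p'}]=\frac{v^k-v^{-k}}{\kappa_1}\,\Theta_{p+p'}
\end{equation}
whenever $\det(p,p')>0$, $\{\gcd(p),\gcd(p')\}=\{1,k\}$, and the triangle with vertices $0,p,p+p'$ has no interior lattice point. Here, for $w$ primitive,
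$$
1+\sum_{k\ge1}\Theta_{kw}t^k=\exp\Big(\sum_{k\ge1}\frac{\kappa_kP_{kw}t^k}k\Big).
$$
Let $\Lambda$ be the ring of symmetric functions, with its usual elements $\mathsf p_k,e_k,h_k,s_\nu$. For primitive $w$, write $f\mapsto f[w]$ for the homomorphism $\Lambda\to\CU$ with $\mathsf p_k[w]=P_{kw}$.

Let $\BH$ be the union of the right half-plane and $\{(0,d):d>0\}$. For a partition $\nu$, put $\nu w=\{\nu_1w,\nu_2w,\dots\}$. A configuration $\p\subset\BH$ is a union $\nu^1w_1\cup\dots\cup\nu^kw_k$, where the $w_a$ are primitive and have strictly increasing slopes. Set
$$
E_\p=s_{\nu^1}[w_1]\cdots s_{\nu^k}[w_k].
$$
Let $Z(\p)$ be the Minkowski sum of the segments $[0,p]$ for $p\in\p$. Write $\q\prec\p$ if $|\q|=|\p|$ and $Z(\q)\subsetneq Z(\p)$. There are finitely many such $\q$, and they lie in the convex cone spanned by $\p$. We use the following from \cite[Section 5]{BS}.
\begin{itemize}
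\item The $E_\p$ form a basis of a subalgebra of $\CU$, and those with $\p$ in the right half-plane form a basis of $\CU^>$. Permuting the factors of $E_\p$ changes it by a combination of the $E_\q$ with $\q\prec\p$.
\item We have $\CU=\CU^>\CU^0\CU^<$. Here $\CU^0$ is generated by the $P_{(0,d)}$, and $\CU^<$ is the image of $\CU^>$ under $-1\in SL_2(\Z)$.
\end{itemize}

\subsection{} Let $\zeta(y)=(1-q_1y)(1-q_2y)(1-q_1q_2/y)/(1-y)$. By \cite{N1}, the algebra $\CU^>$ is generated by the $P_{(1,d)}$, and it embeds into the space of symmetric Laurent polynomials by
\begin{equation}\label{eq:shuf}
P_{(1,d_1)}\cdots P_{(1,d_r)}=(q_2-1)^r\,\Sym\Big[z_1^{d_1}\cdots z_r^{d_r}\prod_{k<l}\zeta\Big(\frac{z_k}{z_l}\Big)\Big],
\end{equation}
where $\Sym$ sums over all permutations. Also by \cite{N1}, the element $P_{(r,d)}$ is a nonzero multiple of the polynomial denoted $\bar P_{r,d}$ in \cite{N2}, and it is a minimal shuffle element. In our normalization this means that, if $0<k<r$ and $k$ of its variables are multiplied by $t$, then
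\begin{equation}\label{eq:min}
P_{(r,d)}=o\big(t^{kd/r+k(r-k)}\big)\ \text{ as }t\to\infty,\qquad P_{(r,d)}=o\big(t^{kd/r-k(r-k)}\big)\ \text{ as }t\to0.
\end{equation}

We need two descriptions of $\CS$ from \cite[Section 3 and Lemma 1.6]{N2}.
\begin{itemize}
\item It is generated by the elements $f\cdot\prod_{1\le i,j\le k}(1-q_2z_i/z_j)$, where $k\ge1$ and $f$ is a symmetric Laurent polynomial over $\R$ in $k$ variables.
\item It has an $\R$-basis consisting of the products, in order of weakly increasing slope, of the elements $\bar H_{r,d}$ defined for primitive $w$ by $1+\sum\bar H_{kw}t^k=\exp(\sum\bar P_{kw}t^k/k)$.
\end{itemize}

\subsection{} We now introduce difference operators, in a form adapted to the bar involution. Put
$$
\omega(y)=\frac{y+y^{-1}+m+m^{-1}}{y+y^{-1}-v-v^{-1}}.
$$
Then $\omega(y)=\omega(1/y)$, the expansion of $\omega$ at $0$ is $\exp(\sum\kappa_ky^k/k)$, and
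\begin{equation}\label{eq:zo}
\zeta(y)=q_1(1-q_2y)(1-q_2/y)\,\omega(vy).
\end{equation}

Fix $n\ge1$ and variables $x=(x_1,\dots,x_n)$. For $\lambda\in\Z^n$, write $v^\lambda x=(v^{\lambda_i}x_i)_i$ and $\lambda_{ij}=\lambda_i-\lambda_j$. The \textbf{norm} $\|\lambda\|$ is the Euclidean one.

Given $\lambda^1,\dots,\lambda^l\in\Z^n$ with sum $\lambda$, let $n$ particles start at the positions $v^{-\lambda}x$, and let the $s$-th move multiply the positions by $v^{2\lambda^s}$. For $i<j$, follow the ratio of the positions of particles $i$ and $j$. During each move, let it travel monotonically along edges $\{y/v,vy\}$. If the edge with midpoint $y$ is traversed $T_{ij}(y)$ times in all, set
$$
\Omega_{\lambda^1,\dots,\lambda^l}(x)=\prod_{i<j}\prod_y\omega(y)^{\lfloor T_{ij}(y)/2\rfloor}.
$$
For two moves this reads
\begin{equation}\label{eq:two}
\Omega_{\alpha,\beta}(x)=\prod_{\alpha_i>\alpha_j,\ \beta_i<\beta_j}\ \prod_k\omega(v^kx_i/x_j),
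\end{equation}
where $k$ runs from $|\alpha_{ij}+\beta_{ij}|+1$ to $\alpha_{ij}-\beta_{ij}-1$ in steps of $2$.

\begin{definition}
Let $\BD_n$ be the space of finitely supported, $S_n$-invariant families $F=(F_\lambda)_{\lambda\in\Z^n}$ of elements of $\K(x_1,\dots,x_n)$, with the product
\begin{equation}\label{eq:prod}
(F^1\cdots F^l)_\lambda=\sum_{\lambda^1+\dots+\lambda^l=\lambda}\Omega_{\lambda^1,\dots,\lambda^l}(x)\prod_{s=1}^lF^s_{\lambda^s}\Big(v^{\sum_{a<s}\lambda^a-\sum_{a>s}\lambda^a}x\Big).
\end{equation}
\end{definition}

The product is associative. Indeed, merging two consecutive moves lowers each $T_{ij}(y)$ by an even number, and the lost factors form the $\Omega$ of these two moves. By \eqref{eq:two}, replacing $v$ by $v^{-1}$ in all coefficients is an anti-automorphism $F\mapsto\overline F$. We say that $F$ has degree $(r,d)$ if its coefficients are homogeneous of degree $d$ and vanish unless $\sum\lambda_i=r$.

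Let $\p=\{(\lambda_i,d_i)\}_{i=1}^n$ be a multiset of $n$ vectors, possibly zero. Define $\chi_\p\in\BD_n$ to be supported on $S_n\lambda$, with the following coefficient at $\lambda$: the product, over all $r\in\Z$, of the Schur Laurent polynomials in $\{x_i:\lambda_i=r\}$ with highest weights $\{d_i:\lambda_i=r\}$. For a configuration $\p$, we write $\chi_\p=\chi_{\p^n}$ if $\ell(\p)\le n$, and $\chi_\p=0$ otherwise.

\subsection{} Let $\lambda\in\N^n$ have sum $r$. Consider a word $\bi=(i_1,\dots,i_r)$ in which each letter $i$ occurs $\lambda_i$ times. It defines $r$ moves by unit vectors, and hence a factor $\Omega_\bi$. If $i_k$ is the $j$-th occurrence of the letter $i$, put $z_k=v^{2j-1-\lambda_i}x_i$, the midpoint of the $k$-th step. Let $\varphi_\lambda(G)$ be the value of a symmetric Laurent polynomial $G$ at these $z_k$, and put
\begin{equation}\label{eq:Pi}
\Pi_\lambda=\frac{(q_2-1)^r}{\Omega_\bi}\prod_{k<l}\zeta\Big(\frac{z_k}{z_l}\Big)\ \ne0.
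\end{equation}
This does not depend on $\bi$. Indeed, swapping distinct letters $i_k,i_{k+1}$ divides $\Omega_\bi$ by $\omega(vy)/\omega(v/y)$, where $y=z_k/z_{k+1}$, and this equals $\zeta(y)/\zeta(1/y)$ by \eqref{eq:zo}.

\begin{proposition}\label{prop:pi}
There is a homomorphism $\pi_n:\CU^>\to\BD_n$ with $\pi_n(P_{(1,d)})=\chi_{\{(1,d)\}}$, and it commutes with the bar involutions. If $G$ has $r$ variables, then $\pi_n(G)$ is supported on the $\lambda\in\N^n$ with sum $r$, and
$$
\pi_n(G)_\lambda=\varphi_\lambda(G)/\Pi_\lambda.
$$
In particular, this coefficient only involves the $x_i$ with $\lambda_i>0$, and it does not depend on $n$.
\end{proposition}

\begin{proof}
Apply $\varphi_\lambda$ to \eqref{eq:shuf}. Since $\zeta(v^2)=0$, only the permutations that come from words contribute. The result is $\Pi_\lambda\sum_\bi z_1^{d_1}\cdots z_r^{d_r}\Omega_\bi$. By \eqref{eq:prod}, the last sum is the coefficient at $\lambda$ of $\chi_{\{(1,d_1)\}}\cdots\chi_{\{(1,d_r)\}}$. The elements \eqref{eq:shuf} span $\CU^>$, so all the assertions follow.
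\end{proof}

\begin{lemma}\label{lem:poles}
Let $F=\pi_n(G)$ with $G\in\CU^>$. Then $F_\lambda$ has at most simple poles on the torus, along the divisors
\begin{equation}\label{eq:pole}
x_j=v^ex_i,\qquad e\in\{|\lambda_{ij}|+2,\ |\lambda_{ij}|+4,\ \dots,\ \lambda_i+\lambda_j\},\qquad i\ne j.
\end{equation}
For such a divisor, define $\lambda'$ by changing $(\lambda_i,\lambda_j)$ to $\big(\frac{\lambda_i+\lambda_j+e}2,\frac{\lambda_i+\lambda_j-e}2\big)$. Then $\|\lambda'\|>\|\lambda\|$, and on the divisor
\begin{equation}\label{eq:swap}
\varphi_\lambda(G)(x)=\varphi_{\lambda'}(G)(v^{\lambda'-\lambda}x).
\end{equation}
Hence $F_\lambda$ is a Laurent polynomial if all coefficients of $F$ of larger norm vanish.
\end{lemma}

\begin{proof}
The factors $\Omega_\bi$ have no poles depending on $m$, so neither does $F_\lambda$. It is therefore enough to find the binomial factors of $\Pi_\lambda$ which do not involve $m$. Suppose $\lambda_i\ge\lambda_j$, put $y=x_i/x_j$, and use a word in which all letters $i$ precede all letters $j$. Up to constants and monomials, the relevant factors $(1-v^{-2}z_k/z_l)/(1-z_k/z_l)$ telescope to
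$$
\prod_e\frac{1-v^{-e}y}{1-v^{e-2}y},
$$
with $e$ as in \eqref{eq:pole}. By \eqref{eq:two}, the factor $\Omega_\bi^{-1}$ contributes $\prod_e(1-v^{e-2}y)(1-v^ey)$. The total is $\prod_e(1-v^{-e}y)(1-v^ey)$, which proves the first assertion.

Passing from $(\lambda,x)$ to $(\lambda',v^{\lambda'-\lambda}x)$ keeps the initial positions of the particles. On the divisor, it exchanges the final positions of $i$ and $j$. So the multiset of the $z_k$ is unchanged, which gives \eqref{eq:swap}. If $F_{\lambda'}=0$, then $\varphi_\lambda(G)$ vanishes on the divisor and the pole disappears.
\end{proof}

\begin{proposition}\label{prop:int}
We have $\pi_1(P_p)=\chi_{\{p\}}$, and the $E_\p$ with $\p$ in the right half-plane form an $\R$-basis of $\CS$. The algebra $\pi_n(\CS)$ is generated by the $\chi_\p$ for which all vectors of $\p$ have first coordinate $1$.
\end{proposition}

\begin{proof}
In $\BD_1$ we have $\chi_{\{p\}}\chi_{\{p'\}}=v^{\det(p,p')}\chi_{\{p+p'\}}$. The assignment $P_p\mapsto\chi_{\{p\}}$ sends $\Theta_{jw}$ to $\kappa_1\frac{v^j-v^{-j}}{v-v^{-1}}\chi_{\{jw\}}$. In the situation of \eqref{eq:rel}, put $j=\gcd(p+p')$. Pick's formula gives $\det(p,p')=j+k-1$, and this is divisible by $jk$. So $j=1$ or $k=1$, and the assignment respects \eqref{eq:rel}. It agrees with $\pi_1$ on the $P_{(1,d)}$, hence on $\CU^>$.

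Let $(r,d)=tw$ with $w$ primitive, and put $a=r/t$ and $y_i=z_{i+1}/(q_1z_i)$. By \cite[Remark 4.2]{N2}, the element $\bar P_{r,d}$ equals $(q_2-1)^r(q_3-1)^r/(q_3^t-1)$ times
$$
\Sym\Big[\frac{\prod_{i=1}^rz_i^{\lfloor id/r\rfloor-\lfloor(i-1)d/r\rfloor}\sum_{s=0}^{t-1}y_{a(t-1)}\cdots y_{a(t-s)}}{\prod_{i=1}^{r-1}(1-y_i)}\prod_{k<l}\zeta\Big(\frac{z_k}{z_l}\Big)\Big].
$$
Only the identity permutation survives under $\varphi_{(r)}$. There $y_i=q_3$, and the monomial equals $v^{r-t}x_1^d$. Thus $\bar P_{r,d}=(-1)^{r-1}v^{r-t}P_{(r,d)}$, and so $\bar H_{r,d}=(-v)^{r-t}e_t[w]$. This proves the second assertion.

Finally, $\prod_{i,j\le k}(1-q_2z_i/z_j)$ is killed by $\varphi_\lambda$ if some $\lambda_i\ge2$. Otherwise its value is a unit times $\Pi_\lambda$, by \eqref{eq:zo}. This computes the images of the generators of $\CS$.
\end{proof}

\subsection{} Any finite subset of $\BH$ can be moved into the right half-plane by $SL_2(\Z)$. Hence the $E_\p$ with $\p\subset\BH$ span an $\R$-algebra $\CS^{\ge}$, and $\overline{E_\p}\in E_\p+\sum_{\q\prec\p}\R E_\q$. By the Kazhdan--Lusztig lemma, there are unique elements
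\begin{equation}\label{eq:b}
b_\p=\overline{b_\p}\ \in\ E_\p+\sum_{\q\prec\p}v\Z[v,m^{\pm1}]\,E_\q.
\end{equation}
They form a basis of $\CS^\ge$, and those with $\p$ in the right half-plane form a basis of $\CS$. Uniqueness implies that $b_{\nu w}=s_\nu[w]$, and that
\begin{equation}\label{eq:gb}
g(b_\p)=b_{g\p}\qquad\text{whenever }\p,\,g\p\subset\BH.
\end{equation}
We write $b_\p b_\q=\sum_\br M_{\p,\q}^\br\,b_\br$.

\section{The leading terms}

\subsection{}\label{sub:val} This Section proves Lemma \ref{lem:main}. Let $\val$ be the $v$-adic valuation of $\K$, which is trivial on $\Q(m)$. For $\xi\in\mathbb R^n$, extend it to $\K(x_1,\dots,x_n)$ by
$$
\val_\xi\Big(\sum f_\gamma x^\gamma\Big)=\min_\gamma\,(\val f_\gamma+\gamma\cdot\xi).
$$
The congruence $F\equiv G$ in $\BD_n$ means that $\val_0(F_\lambda-G_\lambda)>0$ for all $\lambda$.

For $y=v^kx_i/x_j$ we have
$$
\val_\xi\omega(y)=\max(0,\,1-|\val_\xi y|),
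$$
and $\omega(y)-1$ has positive valuation if $|\val_\xi y|>1$. In particular $\val_\xi\Omega\ge0$.

To be more precise, place each particle on the real line, at the valuation of its position. Suppose the difference of two particles is at distance $\delta$ from $2\Z$. If $\delta=0$, this pair contributes $0$ to $\val_\xi\Omega$. If $\delta>0$ and the two particles pass each other $T$ times, it contributes $\delta\lfloor T/2\rfloor$.

\begin{lemma}\label{lem:Pi}
Let $i,j,e,\lambda'$ be as in Lemma \ref{lem:poles}. Suppose $\xi_j=\xi_i+e$, and put $\xi'=\xi+\lambda'-\lambda$. Then $\val_{\xi'}\Pi_{\lambda'}\ge\val_\xi\Pi_\lambda$.
\end{lemma}

\begin{proof}
For $\lambda$, particle $i$ moves on the real line from $a$ to $b$, and particle $j$ from $c$ to $d$, where $a<c\le b<d$. For $\lambda'$, the final positions are exchanged. In \eqref{eq:Pi}, use the words
$$
i^{\lambda_i}\,j^{\lambda_j}\,\mathbf k\qquad\text{and}\qquad i^{\lambda_i}\,j^{\lambda'_j}\,i^{\lambda'_i-\lambda_i}\,\mathbf k,
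$$
where $\mathbf k$ is any word in the other letters. They give the same sequence of valuations of the $z_k$, and hence the same valuation of the product of $\zeta$'s. So we must show that $\val\Omega$ for the second word is at most that for the first.

The pair $(i,j)$ has $\delta=0$. Let another particle move from $s$ to $t$. It has the same $\delta$ with $i$ as with $j$, and we may assume $\delta>0$. Let $A,B,C,D\in\{0,1\}$ be the truth values of
$$
a<s,\qquad s<b<t,\qquad c<s,\qquad s<d<t.
$$
This particle contributes $\delta(AB+CD)$ to the first word and $\delta(AD+CB)$ to the second. We have $A\ge C$. If $A>C$, then $s<c\le b<d$, so $B\ge D$. Thus $(A-C)(B-D)\ge0$, as required.
\end{proof}

\begin{proposition}\label{prop:bound}
Let $w$ be a primitive vector of slope $\mu$ in the right half-plane, and let $F=\pi_n(f[w])$ with $f\in\Lambda\otimes\Q$. Then
$$
\val_\xi F_\lambda\ge\mu\,\lambda\cdot\xi\qquad\text{for all }\lambda\text{ and }\xi.
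$$
\end{proposition}

\begin{proof}
By \eqref{eq:prod}, the inequality is preserved under products, because $\val\Omega\ge0$ and the effects of the shifts cancel. So assume $f[w]=P_{(r,d)}$, and use descending induction on $\|\lambda\|$. If $\lambda$ has a single nonzero entry $\lambda_i$, then $F_\lambda=x_i^d$ by Proposition \ref{prop:int}.

Otherwise choose $j$ with $0<\lambda_j<r$. The function $\Pi_\lambda$ grows like $x_j^{\lambda_j(r-\lambda_j)}$ as $x_j\to\infty$, and like its inverse as $x_j\to0$. So \eqref{eq:min} gives $F_\lambda=o(x_j^{\mu\lambda_j})$ at both ends. Partial fractions in $x_j$ yield
\begin{equation}\label{eq:pf}
F_\lambda=\sum_t\varrho_t\,\frac{(x_j/t)^{\lceil\mu\lambda_j\rceil}}{1-x_j/t},\qquad\varrho_t=\big[(1-x_j/t)F_\lambda\big]_{x_j=t},
\end{equation}
where $t=v^{\pm e}x_i$ runs over the poles \eqref{eq:pole}.

Fix $t$, and let $\eta$ be obtained from $\xi$ by replacing $\xi_j$ with $\val_\xi t$. Define $\lambda'$ and $\eta'$ as in Lemma \ref{lem:Pi}, exchanging $i$ and $j$ if necessary. The substitution $x_j=t$ preserves the valuation $\val_\eta$ of every binomial factor of $\Pi_\lambda$ other than $1-x_j/t$, which has valuation $0$. It can only raise the valuation of a Laurent polynomial. Hence \eqref{eq:swap}, Lemma \ref{lem:Pi} and induction give
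$$
\val_\xi\varrho_t\ \ge\ \val_{\eta'}\varphi_{\lambda'}(P_{(r,d)})-\val_\eta\Pi_\lambda\ \ge\ \val_{\eta'}F_{\lambda'}\ \ge\ \mu\,\lambda'\cdot\eta'.
$$
Moreover $\lambda'\cdot\eta'=\lambda\cdot\eta$, as both are the sum of the valuations of the $z_k$. For $0\le\theta\le1$ we have $\theta\val y-\val(1-y)\ge0$ when $y=x_j/t$. So each term of \eqref{eq:pf} has valuation at least $\mu\lambda\cdot\eta+\mu\lambda_j(\xi_j-\eta_j)=\mu\lambda\cdot\xi$.
\end{proof}

\begin{proposition}\label{prop:slope}
For $w=(r,d)$ primitive with $r>0$, we have $\pi_n(s_\nu[w])\equiv\chi_{\nu w}$.
\end{proposition}

\begin{proof}
Put $\mu=d/r$ and $F=\pi_n(f[w])$. By Lemma \ref{lem:poles}, the coefficient $F_\lambda$ has a Laurent expansion $\sum F_{\lambda,\gamma}x^\gamma$ over $\Q(m)((v))$, which converges for $\val_\xi$ whenever $\xi$ lies in the open set
\begin{equation}\label{eq:U}
U_\lambda=\big\{\xi:\ |\xi_{ij}|<|\lambda_{ij}|+2\text{ for all }i,j\big\}.
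\end{equation}
By Proposition \ref{prop:bound}, the affine function $\val F_{\lambda,\gamma}+(\gamma-\mu\lambda)\cdot\xi$ is non-negative on $U_\lambda$. If $\gamma\ne\mu\lambda$, it is therefore positive there. So there is $\psi_\lambda(f)\in\Q(m)$, equal to $0$ unless $\lambda\in r\N^n$, such that
\begin{equation}\label{eq:psi}
\val_\xi\big(F_\lambda-\psi_\lambda(f)x^{\mu\lambda}\big)>\mu\,\lambda\cdot\xi\qquad\text{for all }\xi\in U_\lambda.
\end{equation}
Since $0\in U_\lambda$, it suffices to prove that $\psi_{r\nu}(f)$ is the coefficient of $s_\nu$ in $f$, for every partition $\nu$ with at most $n$ parts. We will compute it at a different point of $U_\lambda$.

\begin{claim}\label{claim:e}
Let $\lambda\in r\N^n$. Then $\pi_n(e_k[w])_\lambda$ equals $x^{\mu\lambda}$ if $\lambda/r$ is a permutation of $(1^k,0^{n-k})$, and it vanishes otherwise.
\end{claim}

To prove the Claim, take the limit of $x^{-\mu\lambda}F_\lambda$ as $x_1\to\infty$, then $x_2\to\infty$, and so on. For $f=\mathsf p_j$, it is $1$ if $\lambda$ has a single nonzero entry $jr$, and $0$ otherwise, by \eqref{eq:min}. All factors $\Omega$ tend to $1$. So for general $f$, the limit is the coefficient of $y^{\lambda/r}$ in $f(y_1,\dots,y_n)$.

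Now let $f=e_k$, and suppose all coefficients of norm larger than $\|\lambda\|$ vanish. Then $F_\lambda$ is a Laurent polynomial, and Proposition \ref{prop:bound} forces it to be a constant multiple of $x^{\mu\lambda}$. The constant is the limit just computed. By descending induction, $F_\lambda=0$ for $\|\lambda\|^2>r^2k$, and $F_\lambda=x^{\mu\lambda}$ on the orbit of $r(1^k,0^{n-k})$. Every other element of $r\N^n$ with sum $rk$ has larger norm, so the Claim follows.

Let now $f=e_{k_1}\cdots e_{k_l}$ and $\lambda=r\nu$. Choose $1>\epsilon_1>\dots>\epsilon_n>0$ such that $1,\epsilon_1,\dots,\epsilon_n$ are linearly independent over $\Q$, and take $\xi=\lambda+\epsilon\in U_\lambda$. Expand $F_\lambda$ by \eqref{eq:prod}. A term can affect $\psi_\lambda(f)$ only if $\val_\xi\Omega=0$ and each of its other factors attains the bound of Proposition \ref{prop:bound}. Valuations lie in $\Z+\Z^n\cdot\epsilon$, so the latter forces $\mu\lambda^s\in\Z^n$, that is, $\lambda^s\in r\N^n$. By the Claim, $\lambda^s/r$ then consists of $k_s$ ones and $n-k_s$ zeros, and the term equals $x^{\mu\lambda}\Omega$.

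The particles start at $\epsilon_1>\dots>\epsilon_n$ and finish in the same order. If some partial sum $\lambda^1+\dots+\lambda^s$ is not weakly decreasing, then two particles pass each other at least twice, and $\val_\xi\Omega>0$. Otherwise no particles pass, and $\val_\xi(\Omega-1)>0$. Thus $\psi_{r\nu}(f)$ counts the ways of building $\nu$ from vertical strips of sizes $k_1,\dots,k_l$. By Pieri's rule, this is the coefficient of $s_\nu$ in $f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Write $E_\p=s_{\nu^1}[w_1]\cdots s_{\nu^k}[w_k]$, with slopes $\mu_1<\dots<\mu_k$, and expand $\pi_n(E_\p)_\lambda$ by \eqref{eq:prod}. By Proposition \ref{prop:bound}, the term indexed by $\lambda^1,\dots,\lambda^k\in\N^n$ satisfies
$$
\val_0\ \ge\ \sum_{a<b}(\mu_b-\mu_a)\,\lambda^a\cdot\lambda^b.
$$
So we may discard it unless the $\lambda^a$ have disjoint supports. In that case the shifts have no effect, since each factor only involves the variables in its own support.

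By Proposition \ref{prop:slope}, the remaining terms correspond to the distinct arrangements of $\p^n$ as a sequence $(\lambda_i,d_i)_{i=1}^n$ with the given $\lambda$. There are none if $\ell(\p)>n$. Modulo $v$, formula \eqref{eq:two} reduces to the product of $1/(1-x_i/x_j)$ over the pairs with $\lambda_i=\lambda_j$ and $d_i<d_j$. Hence
$$
\pi_n(E_\p)_\lambda\equiv\sum_{\text{arrangements}}\frac{x_1^{d_1}\cdots x_n^{d_n}}{\prod_{\lambda_i=\lambda_j,\ d_i<d_j}(1-x_i/x_j)}.
$$
This is $(\chi_\p)_\lambda$, by Weyl's character formula.
\end{proof}

\section{The spherical double affine Hecke algebra}\label{sec:daha}

\subsection{} In this Section $n$ is fixed, and we identify a configuration $\p$ with $\p^n$ when $\ell(\p)\le n$. For $w=(r,d)\in\Z^2$, define the \textbf{translation} $\tau_w$ of $\BD_n$ by
$$
(\tau_wF)_{\lambda+(r,\dots,r)}=(x_1\cdots x_n)^dF_\lambda.
$$
It commutes with the bar involution, preserves congruences, and sends $\chi_\p$ to $\chi_{\p+w}$. Let $\mathsf t_w=\tau_w(1)$. If $F$ and $G$ have degrees $p$ and $p'$, then \eqref{eq:prod} gives
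$$
\mathsf t_wF=v^{\det(w,p)}\tau_wF,\qquad F\,\mathsf t_w=v^{-\det(w,p)}\tau_wF,
$$
and consequently
\begin{equation}\label{eq:tau}
\tau_w(F)\,\tau_w(G)=v^{\det(w,\,p'-p)}\,\tau_{2w}(FG).
\end{equation}

Let $\bA_n$ be the $\R$-algebra generated by $\pi_n(\CS)$ and all the $\mathsf t_w$. Since $\pi_n(\CS)$ contains $\mathsf t_{(1,0)}$ and $\mathsf t_{(1,1)}$, every element of $\bA_n$ has a translate in $\pi_n(\CS)$. In particular, each coefficient $F_\lambda$ of an element of $\bA_n$ has a Laurent expansion converging on the set \eqref{eq:U}.

\begin{remark}
Put $t=-vm$. Give the weight $t^{-1/2}(v-ty)/(v-y)$ to each traversal of an edge in the direction that increases the ratio $y$. The two directions of an edge then have total weight $\omega(y)$, and $\BD_n$ becomes an algebra of $v^2$-difference operators in which $\pi_n(P_{(1,0)})$ is Macdonald's operator. Thus $\bA_n$ is an integral form of the spherical double affine Hecke algebra of $GL_n$, and $\pi_n$ is the map of \cite{SV1} up to normalization. We will not use this.
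\end{remark}

\begin{lemma}\label{lem:top}
Let $F\in\bA_n$. If all coefficients of $F$ of norm larger than $\|\lambda\|$ vanish, then $F_\lambda\in\R[x_1^{\pm1},\dots,x_n^{\pm1}]$. Hence $F=\overline F\equiv0$ implies $F=0$.
\end{lemma}

\begin{proof}
We may assume that $F$ is homogeneous. Translations then preserve the ordering of its coefficients by norm, so $F_\lambda$ is a Laurent polynomial over $\K$ by Lemma \ref{lem:poles}. By Proposition \ref{prop:int} and \eqref{eq:prod}, it is also a Laurent polynomial over $\R$ divided by binomials $1-v^ex_i/x_j$. Gauss's lemma gives the first assertion. The second follows, since a bar-invariant element of $v\Z[v,m^{\pm1}]$ is zero.
\end{proof}

\begin{proposition}\label{prop:finite}
For every multiset $\p$ of $n$ vectors, there is a unique $c^n_\p\in\bA_n$ with $\overline{c^n_\p}=c^n_\p\equiv\chi_\p$. These elements form an $\R$-basis of $\bA_n$ and are linearly independent over $\K$. Moreover:
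\begin{enumerate}
\item[(a)] $c^n_\p$ has degree $|\p|$, and it equals $\chi_\p$ plus terms of smaller norm.
\item[(b)] For a configuration $\p$ in the right half-plane, $\pi_n(b_\p)$ equals $c^n_\p$ if $\ell(\p)\le n$, and it vanishes otherwise.
\item[(c)] If $w$ has large first coordinate, the coefficient of $c^n_\br$ in $c^n_\p c^n_\q$ is
$$
v^{\det(w,\,|\p|-|\q|)}\,M_{\p+w,\ \q+w}^{\br+2w}.
$$
\item[(d)] For $g\in SL_2(\Z)$, the linear map $c^n_\p\mapsto c^n_{g\p}$ is an algebra automorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness is Lemma \ref{lem:top}. By \eqref{eq:b} and Lemma \ref{lem:main}, the element $\pi_n(b_\p)$ is bar-invariant and congruent to $\chi_\p$. This proves (b). For an arbitrary multiset $\p$, we may take $c^n_\p=\tau_{-w}\pi_n(b_{\p+w})$ for any $w$ such that $\p+w$ lies in the right half-plane. Uniqueness gives $\tau_wc^n_\p=c^n_{\p+w}$ for all $w$, so these elements span $\bA_n$.

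A coefficient of $c^n_\p$ of maximal norm is a bar-invariant Laurent polynomial over $\R$. Being congruent to the corresponding coefficient of $\chi_\p$, it is equal to it. This proves (a), and with it linear independence. Part (c) follows from (b) and \eqref{eq:tau}.

It suffices to prove (d) for the two elementary matrices which generate $SL_2(\Z)$. For these, we can choose $w$ such that both $w$ and $gw$ have arbitrarily large first coordinate. Then \eqref{eq:gb} gives
$$
M_{\p+w,\ \q+w}^{\br+2w}=M_{g\p+gw,\ g\q+gw}^{g\br+2gw}.
$$
Since $g$ preserves determinants, (c) shows that the structure constants are invariant.
\end{proof}

\subsection{}\label{sub:ext} We can now extend $\pi_n$ to the whole algebra. For primitive $w$, consider the linear map $\Lambda\to\bA_n$ which sends $s_\nu$ to $c^n_{\nu w}$, or to $0$ if $\ell(\nu)>n$. It is a ring homomorphism, by Proposition \ref{prop:finite}(b) and (d). Define $\pi_n(P_{kw})$ to be the image of $\mathsf p_k$.

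Each relation \eqref{eq:rel} can be moved into the right half-plane, where it holds. Collinear generators can be moved to the vertical axis, where $\pi_n(P_{(0,d)})=\sum x_i^d$ by Proposition \ref{prop:finite}(a), so they commute. We obtain a homomorphism
$$
\pi_n:\CU\to\bA_n\otimes_\R\K,\qquad\pi_n(\bU)\subset\bA_n,
$$
which commutes with $SL_2(\Z)$ and with the bar involutions.

Proposition \ref{prop:finite}(a) also gives $\pi_n(P_{(-1,d)})=\chi_{\{(-1,d)\}}$. Therefore $\pi_n|_{\CU^<}$ is obtained from $\pi_n|_{\CU^>}$ by the automorphism $F_\lambda(x)\mapsto F_{-\lambda}(x^{-1})$ of $\BD_n$.

\section{The canonical basis}\label{sec:limit}

\subsection{} We now let $n$ vary. By Koike \cite{Ko}, the ring $\Lambda\otimes\Lambda$ has a $\Z$-basis of universal characters
$$
s_{[\nu,\nu']}=s_\nu\otimes s_{\nu'}+\text{terms of smaller total degree}.
$$
Evaluate the two factors at $u_1,\dots,u_N$ and at their inverses. If $N\ge\ell(\nu)+\ell(\nu')$, the result is the Schur Laurent polynomial with highest weight $(\nu_1,\nu_2,\dots,0,\dots,0,\dots,-\nu'_2,-\nu'_1)$.

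\begin{lemma}\label{lem:stable}
For every $F\in\CU$, there are coefficients $f_\q\in\Q(m)[v^{-1}]$, indexed by finitely many configurations, such that $\pi_n(F)\equiv\sum f_\q\chi_\q$ for all large $n$.
\end{lemma}

\begin{proof}
We may assume that $F=F^>F^0F^<$ with homogeneous factors. For $\lambda$ in the support of $\pi_n(F)$, the sum $\sum|\lambda_i|$ is bounded independently of $n$. So fix the nonzero entries $\lambda_1,\dots,\lambda_l$, take $\lambda=(\lambda_1,\dots,\lambda_l,0^N)$, and write $x=(y_1,\dots,y_l,u_1,\dots,u_N)$.

Let $\Gamma$ be the polynomial ring over $\Q(m)[v^{\pm1}]$ in the $y_i^{\pm1}$ and in the power sums $\mathsf p_k(u)$, $k\ne0$. It suffices to find an element of $\Gamma$ which is congruent to $\pi_n(F)_\lambda$ for all large $n$. Indeed, we may then average it over the stabilizer of $(\lambda_1,\dots,\lambda_l)$, and expand it in Schur polynomials in $y$ and universal characters in $u$.

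We first do this for the valuation $\val_\xi$ with $\xi=\pm(\epsilon_1,\dots,\epsilon_l,0^N)$, where the $\epsilon_i\in(0,1)$ are distinct. By \eqref{eq:prod},
$$
\pi_n(F)_\lambda=\sum_\alpha\Omega_{\alpha,\lambda-\alpha}(x)\cdot\pi_n(F^>)_\alpha(v^{\alpha-\lambda}x)\cdot\pi_n(F^0)_0(v^{2\alpha-\lambda}x)\cdot\pi_n(F^<)_{\lambda-\alpha}(v^\alpha x).
$$
Here $\alpha\in\N^n$ has a fixed sum and $\alpha-\lambda\in\N^n$. The $\alpha$ fall into a bounded number of $S_N$-orbits. Take a representative whose last $N$ entries are $a_1\ge\dots\ge a_k>0=a_{k+1}=\dots=a_N$, and consider the factors of its term.
\begin{itemize}
\item The factor coming from $F^0$ is a polynomial in $y_i^{\pm1}$, $u_1^{\pm1},\dots,u_k^{\pm1}$ and the power sums of $u$.
\item The factors coming from $F^>$ and $F^<$ are rational functions of $y,u_1,\dots,u_k$, independent of $n$. In each binomial of their denominators, the two monomials have different valuations. For two variables $u$ this follows from Lemma \ref{lem:poles}, and otherwise from the choice of $\epsilon$. So these factors are convergent Laurent series.
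\item The factors of $\Omega$ in the variables $y,u_1,\dots,u_k$ are also convergent Laurent series, apart from one factor $1/(1-u_i/u_j)$ whenever $a_i>a_j$.
\item For $j>k$, formula \eqref{eq:two} gives factors $\omega(v^ey_i/u_j)$ with $e\ge2$, and $\omega(v^eu_i/u_j)$ with $e\ge1$. Remove $1/(1-u_i/u_j)$ when $e=1$. The logarithm of each factor is then a series in $1/u_j$ without constant term, whose terms have positive valuations tending to infinity. So the product over $j>k$ is a convergent series in $y,u_1,\dots,u_k$ and the power sums of $u$, independent of $n$.
\end{itemize}
The term is therefore $T/\prod_{a_i>a_j}(1-u_i/u_j)$, where $T$ is invariant under the stabilizer of $a$. Up to positive valuation, $T$ equals an element of $\Gamma[u_1^{\pm1},\dots,u_k^{\pm1}]$ which does not depend on $n$. The sum of the terms over the orbit is
$$
\sum_{\sigma\in S_N}\sigma\Big(\frac T{\prod_{i<j}(1-u_i/u_j)}\Big).
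$$
As an operator on $T$, this is $\Gamma$-linear and does not lower valuations. By the Jacobi--Trudi formula, it sends $u_1^{-d_1}\cdots u_k^{-d_k}$ to $\det\big(h_{d_i-i+j}(u^{-1})\big)_{i,j\le k}$ once $N$ is large. We thus obtain $G^\pm\in\Gamma$ such that $\pi_n(F)_\lambda-G^\pm$ has positive valuation at $\pm(\epsilon,0)$ for all large $n$.

The set $U_\lambda$ contains $0$ and $\pm(\epsilon,0)$, so one Laurent expansion of $\pi_n(F)_\lambda$ is valid at all three points. Its coefficient of $y^\gamma$ is congruent to that of $G^+$ if $\gamma\cdot\epsilon\le0$, and to that of $G^-$ otherwise. Combining these coefficients gives the required element of $\Gamma$.
\end{proof}

\begin{proposition}\label{prop:limit}
For every configuration $\p$, there is a unique $c_\p\in\CU$ such that $\pi_n(c_\p)=c^n_\p$ for all large $n$. These elements form a $\K$-basis of $\CU$ and an $\R$-basis of $\bU$. In particular, $c_\p$ is the only bar-invariant element of $\bU$ with $\pi_n(c_\p)\equiv\chi_\p$ for all large $n$.
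\end{proposition}

\begin{proof}
Let $\|\p\|$ be the norm of the vector of first coordinates of $\p$. Split $\p$ into its parts $\p^>,\p^0,\p^<$ according to the sign of the first coordinate, and write $\p^0=\nu(0,1)\cup\nu'(0,-1)$. The \textbf{height} of $\p$ is $|\nu|+|\nu'|$. Put
$$
B_\p=b_{\p^>}\cdot s_{[\nu,\nu']}\cdot b_{\p^<}\in\bU.
$$
Here the universal character is evaluated on the two vertical rays, and $b_{\p^<}$ is the image of $b_{-\p^<}$ under $-1\in SL_2(\Z)$. By Subsection \ref{sub:alg}, the $B_\p$ span $\CU$ over $\K$.

For $\alpha\in\N^n$ and $\beta\in-\N^n$ we have $\|\alpha+\beta\|^2\le\|\alpha\|^2+\|\beta\|^2$. Equality holds only for disjoint supports, and then $\Omega_{\alpha,\beta}=1$. Hence Proposition \ref{prop:finite}(a) gives, for large $n$,
\begin{equation}\label{eq:B}
\pi_n(B_\p)=\chi_\p+\sum f_\q\chi_\q+\text{terms of norm less than }\|\p\|.
\end{equation}
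The sum comes from writing $s_{[\nu,\nu']}$ in terms of the variables with $\lambda_i=0$ and the remaining ones. It is finite, and its coefficients $f_\q\in\Z[v^{\pm1}]$ do not depend on $n$. Each $\q$ has the same norm as $\p$ and smaller height.

We construct $c_\p\in\bU$ by induction on the norm and then on the height. Call a sequence $G_n\in\bA_n$ \textbf{stable} if both $G_n$ and $\overline{G_n}$ satisfy the conclusion of Lemma \ref{lem:stable}. The sequence $c^n_\p$ is stable, and so is $\pi_n(F)$ for any $F\in\bU$. Therefore
$$
G_n=\pi_n\Big(B_\p-\sum f_\q c_\q\Big)-c^n_\p
$$
is stable. By \eqref{eq:B}, it is supported in norm less than $\|\p\|$ for large $n$.

Suppose that a stable sequence $G_n$ is supported in norm at most $L<\|\p\|$. By Lemma \ref{lem:top}, its part of norm $L$ is $\sum g^n_\q\chi_\q$ with $g^n_\q\in\R$. The congruence for $G_n$ shows that the terms of degree $\le0$ in $v$ are independent of large $n$. The congruence for $\overline{G_n}$ shows the same for the terms of degree $\ge0$. So $g^n_\q=g_\q$ is independent of large $n$, and $G_n-\pi_n(\sum g_\q c_\q)$ is a stable sequence supported in norm less than $L$. After finitely many such steps we reach zero. This produces
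\begin{equation}\label{eq:tri}
c_\p\in B_\p+\sum_{\q\text{ earlier than }\p}\R\,c_\q\qquad\text{with }\pi_n(c_\p)=c^n_\p\text{ for large }n.
\end{equation}

By \eqref{eq:tri}, the $c_\p$ span $\CU$ over $\K$. They are linearly independent because the $c^n_\p$ are. It follows that a nonzero element of $\CU$ has nonzero image under $\pi_n$ for all large $n$, which gives uniqueness.

Applying $\pi_n$ shows that the structure constants of the $c_\p$ are those of the $c^n_\p$ for large $n$, so they lie in $\R$. The $\R$-span of the $c_\p$ is thus a subalgebra of $\bU$. It contains all the generators $s_\nu[w]=c_{\nu w}$, so it equals $\bU$. The last assertion follows from Proposition \ref{prop:finite}.
\end{proof}

Formula \eqref{eq:tri} also shows that the $B_\p$ form an $\R$-basis of $\bU$. In other words, the triangular decomposition holds integrally, with $\CS$ as its positive part.

\section{The elliptic curve}\label{sec:curve}

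\subsection{} It remains to prove positivity in the half. The perverse sheaves used below are those of Schiffmann \cite{S}, and Claims \ref{claim:dual} and \ref{claim:ic} are versions of his results. We include proofs because we need to compare with \eqref{eq:b} and to keep track of both parameters.

\begin{proposition}\label{prop:pos}
We have $M_{\p,\q}^\br\in\N[v^{\pm1},m^{\pm1}]$ for all $\p,\q,\br\subset\BH$.
\end{proposition}

Let $X$ be an ordinary elliptic curve over $\BF_q$, and let $\sigma$ be an eigenvalue of Frobenius on its $H^1$. For $k\ge1$, specialize
\begin{equation}\label{eq:sp}
v\mapsto-q^{-k/2},\qquad m\mapsto\sigma^kq^{-k/2}.
\end{equation}
Then $\kappa_j$ becomes $v^j|X(\BF_{q^{jk}})|\ne0$. The Hall algebra of $X$ over $\BF_{q^k}$ consists of functions on isomorphism classes of coherent sheaves. For $f,g$ supported in the classes $p,p'\in\BH$ (rank and degree), the product and Green's pairing are
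$$
(fg)(\mathcal F)=v^{-\det(p,p')}\sum_{\mathcal F'\subset\mathcal F}f(\mathcal F/\mathcal F')\,g(\mathcal F'),\qquad(f,g)=\sum_{\mathcal F}\frac{f(\mathcal F)g(\mathcal F)}{|\mathrm{Aut}\,\mathcal F|}.
$$
The coproduct is adjoint to the product.

For primitive $w\in\BH$, let $f\mapsto f\langle w\rangle$ be the homomorphism on $\Lambda$ which sends $h_j$ to the characteristic function of the semistable sheaves of class $jw$. Define $\rho_\p$ like $E_\p$, using $s_\nu\langle w\rangle$ in place of $s_\nu[w]$. We use the following from \cite[Sections 4--6]{BS}.
\begin{itemize}
\item The assignment $P_{jw}\mapsto\frac{v^{-j}-v^j}{\kappa_j}\,\mathsf p_j\langle w\rangle$ identifies the specialization \eqref{eq:sp} of $\CS^\ge$ with the span of the $\rho_\p$.
\item This span is closed under the coproduct, after completion.
\item We have $(E_\p,\rho_\q)=\delta_{\p,\q}$.
\end{itemize}

\subsection{} Let $\fC_p$ be the stack of coherent sheaves of class $p$, which is smooth of dimension $0$. Let $K_0(\fC_p)$ be the inverse limit of the Grothendieck groups of mixed $\ell$-adic complexes on its open substacks of finite type. It is an $\R$-module, in which $v$ acts by $[1](\frac12)$ and $m$ acts by multiplying Frobenius by $\sigma q^{-1/2}$. Taking traces over $\BF_{q^k}$ is compatible with \eqref{eq:sp}, and a class is determined by its traces for all $k$ \cite[1.1.2]{L2}. As $X$ is ordinary, no nontrivial monomial in $q^{1/2}$ and $\sigma q^{-1/2}$ is a root of unity. So the corresponding twists act freely on simple perverse sheaves.

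The semistable sheaves of class $jw$ form a stack isomorphic to that of torsion sheaves of length $j$. It carries the Springer sheaves of \cite{L1}, indexed by the partitions $\nu$ of $j$. These are geometrically simple, self-dual and pure of weight $0$, and their traces are $s_\nu\langle w\rangle$.

A configuration $\p\subset\BH$ determines a Harder--Narasimhan stratum of $\fC_{|\p|}$, whose polygon is the upper boundary of $Z(\p)$. The stratum is a gerbe for a vector group over a product of semistable stacks. The corresponding product of Springer sheaves gives a simple perverse sheaf on it, which we normalize to have weight $0$. Let $J_\p$ be its extension by zero and $I_\p$ its intermediate extension. The trace of $J_\p$ is $\rho_\p$.

Let $\CK_p\subset K_0(\fC_p)$ consist of all sums $\sum f_\p[J_\p]$ with $f_\p\in\R$; these are locally finite. The extensions by zero of all simple perverse sheaves on all strata form a topological $\Z$-basis of $K_0(\fC_p)$. Hence $\CK_p$ is a direct summand with torsion-free quotient over $\R$. Pair $\CS^\ge$ with $\CK=\bigoplus\CK_p$ by $\langle E_\p,[J_\q]\rangle=\delta_{\p,\q}$.

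\begin{claim}\label{claim:dual}
Verdier duality $D$ preserves $\CK$.
\end{claim}

\begin{proof}
Order the vectors $p_1,\dots,p_l$ of $\p$ by increasing slope. Consider the smooth stack of flags of sheaves with these subquotient classes, where $p_1$ is the class of the top quotient. It is proper over $\fC_{|\p|}$. Let $L_\p$ be the direct image of its constant sheaf, normalized to be self-dual.

The trace of $L_\p$ is $\mathbf 1_{p_1}\cdots\mathbf 1_{p_l}$, where $\mathbf 1_p$ is the constant function on $\fC_p$. Expand each $\mathbf 1_p$ by Harder--Narasimhan type and multiply in $\CS^\ge$. This writes the trace as a locally finite combination of the $\rho_\q$. The coefficients are specializations of elements of $\K$ which do not depend on $k$, and whose denominators are products of integers and factors $v^j-v^{-j}$ and $\kappa_j$. So, on each finite type open union of strata, a nonzero multiple of $[L_\p]$ lies in $\CK$. It follows that $[L_\p]\in\CK$.

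The sheaf $L_\p$ is supported on strata whose polygon lies above that of $\p$. On the stratum of $\p$, every flag refines the Harder--Narasimhan filtration, so the trace is $\prod_ah_{\nu^a}\langle w_a\rangle$. Since the $h_\nu$ are unitriangular in the $s_\nu$, the self-dual classes $[L_\p]$ form a topological basis of $\CK$.
\end{proof}

\subsection{} Let $\mathfrak E$ be the stack of extensions with quotient of class $p$ and subsheaf of class $p'$, with its maps $\varpi:\mathfrak E\to\fC_p\times\fC_{p'}$ and $\iota:\mathfrak E\to\fC_{p+p'}$. Put
$$
\Res_{p,p'}=\varpi_!\,\iota^*[e](e/2),\qquad e=\dim\mathfrak E=-\det(p,p').
$$
On traces, this functor induces the coproduct. By the facts quoted from \cite{BS}, it maps $\CK$ to the completed tensor square of $\CK$, and
\begin{equation}\label{eq:adj}
\langle FG,K\rangle=\langle F\otimes G,\Res K\rangle\qquad\text{for }F,G\in\CS^\ge,\ K\in\CK.
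\end{equation}

Over open substacks of finite type, present $\fC_{p+p'}$ as the quotient of a smooth open subset of a Quot scheme by a general linear group, as in \cite[Section 3]{S}. Then $\Res_{p,p'}$ and $\Res_{p',p}$ become the hyperbolic restrictions for two opposite cocharacters. By Braden's theorem \cite{Br}, they preserve pure complexes of weight $0$, and
\begin{equation}\label{eq:braden}
D\circ\Res_{p,p'}\cong\mathrm{flip}\circ\Res_{p',p}\circ D.
\end{equation}

\begin{claim}\label{claim:ic}
The classes $[I_\p]$ lie in $\CK$, and $\langle b_\q,[I_\p]\rangle=\delta_{\p,\q}$.
\end{claim}

\begin{proof}
By Claim \ref{claim:dual}, the duality $D$ has a transpose on $\CS^\ge$, which inverts both $v$ and $m$. It reverses products, by \eqref{eq:adj} and \eqref{eq:braden}. It fixes each $s_\nu[w]$, because the semistable locus is open and the Springer sheaves are self-dual. So it is the composition of the bar involution with the automorphism that inverts $m$ and fixes the $P_p$. Both of these fix $b_\p$, by the uniqueness in \eqref{eq:b}.

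Let $\beta_\p\in\CK$ be the dual basis to the $b_\p$. Then $D\beta_\p=\beta_\p$, and by \eqref{eq:b},
$$
\beta_\p\in[J_\p]+\sum_{\q\succ\p}v\Z[v,m^{\pm1}]\,[J_\q].
$$
The class $\beta_\p-[I_\p]$ is self-dual, and it vanishes on the stratum of $\p$. On any other stratum, the restriction of $I_\p$ has weights $\le0$ and lies in negative perverse degrees. So on every stratum, $\beta_\p-[I_\p]$ is a combination of simple perverse sheaves of negative weight.

If this class were nonzero, choose a stratum with minimal polygon on which it does not vanish. On the open union of the strata with polygon below this one, the class is supported on the chosen stratum, which is closed there. Duality negates weights, so the class cannot be self-dual. Hence $\beta_\p=[I_\p]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
By \eqref{eq:adj} and Claim \ref{claim:ic},
$$
[\Res I_\br]=\sum_{\p,\q}M_{\p,\q}^\br\,[I_\p\boxtimes I_\q].
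$$
The complex $\Res I_\br$ is pure of weight $0$, so its $j$-th perverse cohomology is pure of weight $j$. The class $v^{-j}m^i[I_\p\boxtimes I_\q]$ is $(-1)^j$ times that of a simple perverse sheaf of weight $j$, and these sheaves are pairwise non-isomorphic. The coefficient of $v^{-j}m^i$ in $M_{\p,\q}^\br$ is therefore the multiplicity of this sheaf in the $j$-th perverse cohomology. In particular, it is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The basis is given by Proposition \ref{prop:limit}. Part (a) follows from its uniqueness, since each $\pi_n$ commutes with $SL_2(\Z)$ and with the bar involutions. Proposition \ref{prop:finite}(b) shows that $c_\p=b_\p$ for $\p$ in the right half-plane, which together with Claim \ref{claim:ic} gives (c). Part (d) is then Proposition \ref{prop:finite}(c), and (b) follows from (d) and Proposition \ref{prop:pos}.
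\end{proof}

\begin{thebibliography}{BeLM}

\bibitem[BLM]{BLM} A. Beilinson, G. Lusztig, R. MacPherson, \emph{A geometric setting for the quantum deformation of $GL_n$}, Duke Math. J. 61 (1990).

\bibitem[BeLM]{BeLM} R. Bezrukavnikov, I. Losev, X. Ma, \emph{On the elliptic Hall category}, arXiv:2610.33992.

\bibitem[Bo]{Bo} P. Bousseau, \emph{Strong positivity for the skein algebras of the $4$-punctured sphere and of the $1$-punctured torus}, arXiv:2009.02266.

\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[BS]{BS} I. Burban, O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).

\bibitem[CV]{CV} S. Cautis, E. Vasserot, \emph{Duality functors for Coulomb branches I}, arXiv:2609.39122.

\bibitem[CW]{CW} S. Cautis, H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories}, arXiv:2306.03023.

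\bibitem[FF]{FF} M. Finkelberg, R. Fujita, \emph{Coherent IC-sheaves on type $A_n$ affine Grassmannians and dual canonical basis of affine type $A_1$}, Represent. Theory 25 (2021).

\bibitem[G]{G} D. Gaiotto, \emph{$K_{\mathfrak q}$-algebras}, arXiv:2609.38702.

\bibitem[JN]{JN} S. Jindal, A. Negu\c{t}, \emph{$K$-theoretic Hall algebras and Coulomb branches}, arXiv:2605.19487.

\bibitem[KS]{KS} A. Kapustin, N. Saulina, \emph{The algebra of Wilson--'t Hooft operators}, arXiv:0710.2097.

\bibitem[KO]{KO} Y. Kimura, H. Oya, \emph{Twist automorphisms on quantum unipotent cells and dual canonical bases}, Int. Math. Res. Not. (2021).

\bibitem[Ko]{Ko} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989).

\bibitem[L1]{L1} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

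\bibitem[L2]{L2} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[N1]{N1} A. Negu\c{t}, \emph{The shuffle algebra revisited}, Int. Math. Res. Not. (2014).

\bibitem[N2]{N2} A. Negu\c{t}, \emph{An integral form of quantum toroidal $\fgl_1$}, arXiv (September 2022).

\bibitem[Q]{Q} F. Qin, \emph{Quantum groups via cyclic quiver varieties I}, Compos. Math. 152 (2016).

\bibitem[S]{S} O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, II}, Duke Math. J. 161 (2012).

\bibitem[SV1]{SV1} O. Schiffmann, E. Vasserot, \emph{The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials}, Compos. Math. 147 (2011).

\bibitem[SV2]{SV2} O. Schiffmann, E. Vasserot, \emph{The elliptic Hall algebra and the $K$-theory of the Hilbert scheme of $\mathbb A^2$}, Duke Math. J. 162 (2013).

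\bibitem[T]{T} D. Thurston, \emph{Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA 111 (2014).

\end{thebibliography}

\end{document}
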